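# A proof of Bezdek's conjecture on convex bodies with symmetric sections

Claude

*Autonomous unpublished manuscript*

**Abstract.** K. Bezdek conjectured in 1999 that a convex body in $\mathbb R^3$ all of whose plane sections have an axis of symmetry is an ellipsoid or a body of revolution. We prove this conjecture and its affine version, with no regularity assumption. It is in fact enough that each plane section has some nontrivial symmetry. We also prove the analogues for mirror and rotational symmetry in every dimension and codimension.

## 1. Introduction

A *section* of a convex body $K\subset\mathbb R^n$ is its intersection with an affine subspace that meets $\operatorname{int}K$.

**Bezdek's conjecture.** If every plane section of a convex body $K\subset\mathbb R^3$ has an axis of symmetry, then $K$ is an ellipsoid or a body of revolution.

Alfonseca and Zawalski [2] survey the problem and list both it and its affine version as open. They report that an argument announced by Ódor was found incomplete. The best previous results are the following.

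- Montejano [9] proved that, under Bezdek's hypothesis, a circular section passes through every interior point.
- Arocha, Bracho and Montejano [3] obtained the conclusion assuming that the reflections of the sections extend to affine reflections of $K$.
- The papers [1, 2, 7, 10] use fewer sections, but require the axes or mirrors to be aligned with a fixed point, line or hyperplane.
- For $n\ge4$, suppose the hyperplane sections through one point are bodies of revolution. Then so is $K$ if it has a unique diameter, not containing that point [1]. Zawalski [12] proved the affine statement for central sections of origin-symmetric $C^3$ bodies.

An *affine $O(j)$* is a group that, in suitable affine coordinates $(x,y)$ with $x\in\mathbb R^j$, consists of the maps $(x,y)\mapsto(gx,y)$, $g\in O(j)$. It is a *Euclidean $O(j)$* if the coordinates can be taken orthonormal. Invariance under an $O(1)$ is mirror symmetry. A $d$-dimensional body invariant under an $O(d-1)$ is an (affine) body of revolution.

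**Theorem 1.** Let $K\subset\mathbb R^n$ be a convex body, $2\le d<n$ and $1\le j\le d$.

(a) Every $d$-dimensional section is invariant under an affine $O(j)$ if and only if $K$ is invariant under an affine $O(j+n-d)$.

(b) Every $d$-dimensional section is an ellipsoid or is invariant under a Euclidean $O(j)$ if and only if $K$ is an ellipsoid or is invariant under a Euclidean $O(j+n-d)$.

The case $(n,d,j)=(3,2,1)$ gives Bezdek's conjecture and its affine version. For plane sections a weaker hypothesis suffices.

**Theorem 2.** Let $K\subset\mathbb R^n$, $n\ge3$, be a convex body. If every two-dimensional section has a nontrivial affine symmetry, then $K$ is an affine body of revolution. If every two-dimensional section has a nontrivial isometry, then $K$ is an ellipsoid or a body of revolution.

We do not treat the variants in which only sections through one point are assumed symmetric.

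**Method.** Our local setup resembles the one that Bracho and Montejano [4], following Gromov [5], used for Banach's isometric conjecture. There, after each section is normalized by a canonical ellipsoid, the symmetries of the sections reduce the structure group of the tautological bundle. For non-ellipsoidal sections of revolution, the hyperplane of revolution is rigid and varies continuously, and it satisfies compatibility relations between intersecting sections [4, Lemmas 2.1, 3.4, 3.7].

Our sections are not mutually equivalent, so we obtain the reduction only over an open set of hyperplanes (§4). We derive an analogous compatibility relation by differentiating it (§5). Differentiation of equivalences between sections was used in [6], and Lipschitz reductions in [8]. Compatibility yields symmetries of a slab of $K$ (§6). The next theorem makes them global.

**Theorem 3.** For every convex body $K\subset\mathbb R^n$, $n\ge3$, there is a nonempty open set $\mathcal M$ of hyperplanes meeting $\operatorname{int}K$ with the following property. If $H\in\mathcal M$ and an affine vector field is tangent to $\partial K$ in a neighbourhood of $H\cap\partial K$, then its flow preserves $K$.

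## 2. Conventions

Put $m=n-1$, and write $\operatorname{Aut}$ for the affine symmetry group of a convex body. This group is compact. For standard facts on convexity see [11].

**Sections.** Let $\mathcal H$ be the set of hyperplanes meeting $\operatorname{int}K$. For $H\in\mathcal H$, the set $H\cap\partial K$ is a topological $(n-2)$-sphere depending continuously on $H$. In particular, meeting a given open subset of $\partial K$ is an open condition on $H\in\mathcal H$.

As charts we use the graphs $H_\ell=\{(w,z)\in\mathbb R^m\times\mathbb R:z=\ell(w)\}$, where $\ell$ lies in the space $\mathcal A$ of affine functions on $\mathbb R^m$. We identify $\ell$ with $H_\ell$. The section is affinely equivalent to
$$C_\ell=\{w:(w,\ell(w))\in K\}.$$
On $\mathcal H$, the body $C_\ell$ is locally Lipschitz in $\ell$ in the Hausdorff metric. Hence so are its volume, centroid and covariance matrix.

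**Regular points.** A point of $\partial K$ is *regular* if it has a unique supporting hyperplane. Almost every point is regular, and the unit normal is continuous on the regular points. By the coarea inequality, for almost every $H\in\mathcal H$ almost every point of $H\cap\partial K$ is regular. All relative interior points of a convex subset of $\partial K$ have the same supporting hyperplanes.

**Tangent fields.** An affine vector field $X$ is *tangent* on an open set $U\subset\partial K$ if it is orthogonal to the normal at every regular point of $U$. By the divergence theorem, this means that the distribution $X\mathbf 1_K$ vanishes outside $\partial K\setminus U$. Hence these fields form a Lie algebra $\mathfrak g(U)$. Also, a trajectory of $X$ starting in $U$ stays in $\partial K$ as long as it avoids $\partial K\setminus U$.

If an affine automorphism $g$ maps $U$ into $\partial K$, then $gU$ is open by invariance of domain, and $\mathfrak g(gU)=g_*\mathfrak g(U)$.

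## 3. Proof of Theorem 3

Call a nonempty open set $U\subset\partial K$ *stable* if $\mathfrak g(U')=\mathfrak g(U)$ for every nonempty open $U'\subset U$. Every nonempty open set contains a stable one: maximize $\dim\mathfrak g(U')$.

A *configuration* is a hyperplane $H\in\mathcal H$ together with stable sets $U_1,\dots,U_r$, $r\geq 1$, each meeting $H$. Its *algebra* is $\bigcap_i\mathfrak g(U_i)$. Fix such an algebra $\mathfrak h$ of least dimension. Let $\mathcal M$ be the set of hyperplanes that carry a configuration with algebra $\mathfrak h$. It is open and nonempty.

If $H\in\mathcal M$, then by stability every affine field tangent near $H\cap\partial K$ lies in $\mathfrak h$. So it suffices to show that every $X\in\mathfrak h$ is tangent on all of $\partial K$. We may assume $\mathfrak h\ne0$. Let $\Sigma_X$ be the closure of the set of regular points at which $X$ is not tangent.

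**Step 1. If $H\in\mathcal M$ and $X\in\mathfrak h$, then $H\cap\Sigma_X=\emptyset$.**

Suppose $p\in H\cap\Sigma_X$. By continuity of the normal, there are stable sets $V$ arbitrarily near $p$ with $X\notin\mathfrak g(V)$. A small translate of $H$ meets such a $V$ and still meets every $U_i$. Adding $V$ gives a configuration with a smaller algebra, a contradiction.

**Step 2. If $H\in\mathcal M$ and $g_t$ is the flow of $X\in\mathfrak h$, then $g_tH\in\mathcal M$ and $g_t(H\cap\partial K)\subset\partial K$ for all $t\in\mathbb R$.**

In a chart, take a closed Euclidean ball $\mathcal B\subset\mathcal H$ centred at $H$ whose members all meet every $U_i$. Put
$$Y=\bigcup_{H'\in\mathcal B}H'\cap\partial K,\qquad Y^\circ=\bigcup_{H'\in\operatorname{int}\mathcal B}H'\cap\partial K .$$
The set $Y$ is compact, and $Y^\circ$ is open in $\partial K$.

Let $H'=H_\ell\in\mathcal B$. If $(w,\ell(w))\in\partial K\setminus Y^\circ$, then the hyperplane $\{\ell'\in\mathcal A:\ell'(w)=\ell(w)\}$ misses $\operatorname{int}\mathcal B$. It is therefore the tangent hyperplane of $\mathcal B$ at $\ell$, which happens for at most one $w$. Since $n\ge3$, each $H'\cap U_i$ has more than one point. So $H'$ meets each of the stable sets $U_i'=U_i\cap Y^\circ$.

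In particular $Y$ has points strictly on both sides of $H'$. Since $\operatorname{conv}Y\supset K\cap H'$, the hyperplane $H'$ meets $\operatorname{int}\operatorname{conv}Y$.

The set $J=\{t:g_tY\subset\partial K\}$ is closed and contains $0$. Let $t\in J$ and $H'\in\mathcal B$. Then $g_tH'$ meets $\operatorname{int}K$. With the sets $g_tU_i'$ it forms a configuration whose algebra is $(g_t)_*\mathfrak h=\mathfrak h$. Thus $g_tH'\in\mathcal M$. By Step 1, the compact set $g_tY$ misses $\Sigma_X$, so $J$ contains a neighbourhood of $t$. Hence $J=\mathbb R$, which proves Step 2.

**Step 3. The members of $\mathcal M$ cover $\partial K$.**

Let $\Gamma$ be the connected group generated by the flows of $\mathfrak h$. By Step 2, it preserves the set $N=\bigcup_{H\in\mathcal M}H\cap\partial K$, which is open in $\partial K$. So it preserves the convex body $\overline{\operatorname{conv}}\,N\subset K$. Hence $\overline\Gamma$ is compact and fixes a point of $\operatorname{int}K$, which we take as origin.

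Choose a nonzero linear functional $\xi$ vanishing on the fixed subspace of $\Gamma$. Its Haar average over each $\overline\Gamma$-orbit is zero. On each $\Gamma$-orbit it therefore vanishes identically or takes both signs. By connectedness, $\ker\xi$ meets every $\Gamma$-orbit. So does $\gamma\ker\xi$, for any $\gamma\in\Gamma$.

Take a configuration with algebra $\mathfrak h$. Replacing $U_i$ by $U_i\cap N$, assume $U_i\subset N$. Since $\mathfrak g(U_i)$ is a Lie algebra containing $\mathfrak h$, we have $\mathfrak g(\gamma U_i)=\mathfrak g(U_i)$ for $\gamma\in\Gamma$.

Given $p\in\partial K$, choose $\gamma$ with $p\in\gamma\ker\xi$. This hyperplane contains the origin and meets $\gamma_iU_i$ for suitable $\gamma_i\in\Gamma$. So it belongs to $\mathcal M$.

Steps 1 and 3 give $\Sigma_X=\emptyset$ for all $X\in\mathfrak h$. ∎

## 4. Reduction of the structure group

For a linear subspace $E\subset\mathbb R^m$, let $O(E)$ be its orthogonal group, acting trivially on $E^\perp$. Let $\sigma_E\in O(E)$ be the element equal to $-1$ on $E$. Call $E$ *round* for a compact group $G\subset O(m)$ if $O(E)\subset G$. The word "maximal" refers to inclusion.

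**Lemma 4.** If $E$ is a maximal round subspace, then no nonzero element of the Lie algebra of $G$ anticommutes with $\sigma_E$. There are at most countably many maximal round subspaces.

*Proof.* Such an element $A$ is skew, with $AE\subset E^\perp$ and $AE^\perp\subset E$. So $c=Ae\ne0$ for some unit vector $e\in E$. The Lie algebra contains
$$\tfrac12(A-\sigma_{\mathbb Re}A\sigma_{\mathbb Re})=ce^T-ec^T .$$
The corresponding rotations, together with $O(E)$, generate $O(E\oplus\mathbb Rc)$. This contradicts maximality.

If a round subspace $E'\neq E$ of the same dimension were sufficiently close to $E$, then $\log(\sigma_{E'}\sigma_E)$ would be such an element. So maximal round subspaces are isolated. ∎

Let $P_\ell(w)=b_\ell+\mathrm{Cov}_\ell^{1/2}w$, where $b_\ell$ and $\mathrm{Cov}_\ell$ are the centroid and covariance matrix of $C_\ell$. The body $\widehat C_\ell=P_\ell^{-1}C_\ell$ has centroid $0$ and identity covariance. Hence $\operatorname{Aut}\widehat C_\ell\subset O(m)$. Call a pair $(\ell,E)$ round, or maximal round, if $E$ is so for this group. Round pairs form a closed set.

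**Lemma 5.** Let $\Omega\subset\mathcal H$ be a nonempty open subset of a chart. Let $R$ be a relatively closed set of round pairs projecting onto $\Omega$. Then on some open ball in $\Omega$ there is a Lipschitz family of maximal round pairs $(\ell,F_\ell)$ such that each $F_\ell$ contains a subspace $E$ with $(\ell,E)\in R$.

*Proof.* Let $R_i$ be the set of maximal round pairs $(\ell,F)$ with $\dim F=i$ that have the stated containment property. It is a difference of closed sets, hence $\sigma$-compact. We claim that near each $(\ell_0,F_0)\in R_i$, any two pairs of $R_i$ satisfy
$$\|\sigma_{F'}-\sigma_F\|\le\mathrm{const}\cdot|\ell'-\ell|.$$

Otherwise there are sequences $(\ell,F),(\ell',F')\to(\ell_0,F_0)$ with $\tau=\|\sigma_{F'}-\sigma_F\|>0$ and $|\ell'-\ell|=o(\tau)$. Put $g=\sigma_{F'}\sigma_F$. Along a subsequence, $(g-I)/\tau$ tends to a skew matrix $A\neq0$. Since $\sigma_Fg\sigma_F=g^{-1}$, the matrix $A$ anticommutes with $\sigma_{F_0}$.

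The body $g\widehat C_\ell=\sigma_{F'}\widehat C_\ell$ is within distance $O(|\ell'-\ell|)$ of $\widehat C_\ell$. Hence $\int_{\widehat C_\ell}(\psi\circ g-\psi)=o(\tau)$ for every smooth $\psi$. In the limit,
$$\int_{\widehat C_{\ell_0}}\nabla\psi(w)\cdot Aw\,dw=0.$$
Thus $e^{tA}$ preserves $\widehat C_{\ell_0}$, contradicting Lemma 4. This proves the claim.

So $\bigcup_iR_i$ is a countable union of compact Lipschitz graphs. Their projections cover $\Omega$. By Baire's theorem, one of the projections has an interior point. ∎

Suppose no section in $\Omega$ is an ellipsoid. Then $j=\dim F_\ell<m$. Shrink the ball, and compose $P_\ell$ with a Lipschitz family of orthogonal maps taking $\mathbb R^j\times0$ to $F_\ell$. We obtain the following situation.

> **(R)** $\Omega$ is an open ball, and $T_\ell$, $\ell\in\Omega$, is a Lipschitz family of affine automorphisms of $\mathbb R^m=\mathbb R^j\times\mathbb R^k$, where $j,k\ge1$. The bodies $S_\ell=T_\ell^{-1}C_\ell$ satisfy $0\in\operatorname{int}S_\ell$ and $\operatorname{Aut}S_\ell\subset O(m)$. The subspace $\mathbb R^j\times0$ is maximal round for each $\operatorname{Aut}S_\ell$.

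Put $E_\ell=dT_\ell(\mathbb R^j\times0)$. Let $E(H_\ell)\subset\mathbb R^n$ be its lift to a linear subspace parallel to $H_\ell$.

## 5. The compatibility relation

### First variation

For now, let $T_\ell$ be any Lipschitz family of affine automorphisms such that the bodies $S_\ell=T_\ell^{-1}C_\ell$ contain $0$ in their interiors and are invariant under a fixed group $G\subset O(m)$.

Call $\ell$ *good* if $T$ is differentiable at $\ell$ and almost every point of $H_\ell\cap\partial K$ is regular. Almost every $\ell$ is good. When working at a good parameter, we change affine coordinates so that $\ell=0$ and $T_0=\mathrm{id}$. We write $S=S_0$, and define the affine vector fields
$$B_\lambda=\frac{d}{d\varepsilon}\Big|_{\varepsilon=0}T_{\varepsilon\lambda}\qquad(\lambda\in\mathcal A).$$
They depend linearly on $\lambda$. For $w\in\partial S$ with $(w,0)$ regular, let $(\nu,v)\in\mathbb R^m\times\mathbb R$ be the outer normal of $K$ there, scaled so that $|\nu|=1$.

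**Lemma 6.** At such a point $w$, the boundary of $S_{\varepsilon\lambda}$ has normal velocity $-(\lambda v+\nu\cdot B_\lambda)$ at $\varepsilon=0$. This velocity is the same at any two such points in one $G$-orbit.

*Proof.* Let $\|\cdot\|_K$ be the gauge of $K$. The body $S_{\varepsilon\lambda}$ is defined by
$$\big\|\big(T_{\varepsilon\lambda}w',\ \varepsilon\lambda(T_{\varepsilon\lambda}w')\big)\big\|_K\le1.$$
The left side is differentiable at $(\varepsilon,w')=(0,w)$. Its differential is a positive multiple of $\nu\cdot dw'+(\lambda v+\nu\cdot B_\lambda)\,d\varepsilon$. So on any line through $w$ transversal to $\partial S$, the nearby boundary point $w_\varepsilon$ is differentiable at $0$, with $\nu\cdot\dot w=-(\lambda v+\nu\cdot B_\lambda)$. Using lines through the origin gives the invariance. ∎

**Proposition 7.** Assume (R). After passing to a smaller ball $\Omega$, the following holds. If $H,H'\in\Omega$ and $H'$ is parallel to $E(H)$, then $E(H')=E(H)$.

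*Proof.* Write
$$S_\ell=\{(x,y):y\in D_\ell,\ |x|^2\le\varphi_\ell(y)\}.$$
Here $D_\ell\subset\mathbb R^k$ is a convex body with $0$ in its interior. The function $\sqrt{\varphi_\ell}$ is concave, bounded, and positive on $\operatorname{int}D_\ell$. It depends continuously on $\ell$, locally uniformly on that interior. Identities involving derivatives are understood almost everywhere.

**Step 1. Exceptional profiles.** Consider two sets of parameters, defined by conditions on $\operatorname{int}D_\ell$.

- $Z$ consists of the $\ell$ for which $L\nabla\varphi_\ell$ is polynomial of degree at most $2$, for some affine function $L\neq0$.
- $Z_3\subset Z$ consists of the $\ell$ for which $\varphi_\ell$ is a polynomial of degree at most $3$.

Both are closed, as one sees by normalizing $L$ and taking distributional limits. After shrinking $\Omega$, we may therefore assume that
$$\Omega\cap Z=\emptyset,\qquad\text{or}\qquad\Omega\subset Z_3,\qquad\text{or}\qquad\Omega\subset Z\setminus Z_3.\tag{1}$$

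For $\ell\in Z\setminus Z_3$ the function $L$ is nonconstant, and we claim that
$$\varphi_\ell=q+\kappa\log L,\qquad \deg q\le2,\quad\kappa\ne0,\quad L(0)=1,\quad L>0\text{ on }D_\ell.\tag{2}$$
Use affine coordinates $(t,y')$ with $t=L$. Then $\nabla\varphi_\ell$ is an affine map plus $\beta(y')/t$, with $\beta$ polynomial. Equality of mixed derivatives forces $\beta=(\kappa,0,\dots,0)$ with $\kappa$ constant, and forces the affine map to be a gradient. We have $\kappa\ne0$ because $\ell\notin Z_3$. Since $\varphi_\ell$ is bounded, $L$ has no zero on $D_\ell$. Rescaling $L$ gives (2).

**Step 2. The first-order identities.** Fix a good parameter, normalized as above, and write $D,\varphi$ for its data. Split $B_\lambda$ into its odd and even parts under $x\mapsto-x$:
$$B_\lambda^-=(a_\lambda(y),\,c_\lambda x),\qquad B_\lambda^+=(M_\lambda x,\,b_\lambda(y)).$$
Here $a_\lambda,b_\lambda$ are affine maps and $c_\lambda,M_\lambda$ are matrices. Let $\mathcal A_y\subset\mathcal A$ be the space of affine functions of $y$ alone. The boundary of $S$ consists of the *wall*, lying over $\partial D$, and the *lateral part*, lying over $\operatorname{int}D$.

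Almost every point $(x,y)$ of the wall has $|x|^2<\varphi(y)$. Both $(\pm x,y)$ then lie in the relative interior of a ball contained in $\partial K$. So on the wall $v$ is even in $x$, and $\nu$ has zero $x$-component. Taking odd parts in Lemma 6 gives
$$\nu\cdot B_\lambda^-=0\quad\text{on the wall}\qquad(\lambda\in\mathcal A_y).\tag{3}$$

On the lateral part, rescale $(\nu,v)$ so that $\nu=(2x,-\nabla\varphi)$. Lemma 6 becomes
$$\lambda v+\nu\cdot B_\lambda=-\frac d{d\varepsilon}\Big|_{0}\varphi_{\varepsilon\lambda}(y).$$
Moreover,
$$\nu\cdot B^-_\lambda=x\cdot r_\lambda(y),\qquad\text{where } r_\lambda=2a_\lambda-c_\lambda^T\nabla\varphi .$$
Put $r=r_1$. Taking $\lambda=1$ shows that the odd part of $v$ is $-x\cdot r$. Taking odd parts for $\lambda\in\mathcal A_y$ then gives
$$r_\lambda=\lambda r\qquad(\lambda\in\mathcal A_y).\tag{4}$$
Now take even parts for $\lambda=x_1$. With $M=M_{x_1}$, $b=b_{x_1}$ and $\psi=\frac d{d\varepsilon}\big|_0\varphi_{\varepsilon x_1}$, we get
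$$\psi(y)=x_1\,(x\cdot r(y))-2x\cdot Mx+b(y)\cdot\nabla\varphi(y)\qquad\text{when }|x|^2=\varphi(y).\tag{5}$$

**Step 3. The function $r$ is constant.** Suppose first that $j\ge2$. By (5), the quadratic form $x_1(x\cdot r(y))-2x\cdot Mx$ is a multiple of $|x|^2$ for almost every $y$. Hence $x_1\,x\cdot(r(y)-r(y'))$ is a multiple of $|x|^2$. It vanishes at $x=e_2$, so it is zero, and $r(y)=r(y')$.

Now let $j=1$, and suppose $r$ is not constant. If $\lambda\in\mathcal A_y$ and $c_\lambda=0$, then $\lambda r=2a_\lambda$ is affine by (4). But $\lambda r$ cannot be affine for two linearly independent $\lambda$. Indeed, such $\lambda$ are coprime polynomials, and unique factorization would make $r$ constant.

So the linear map $\lambda\mapsto c_\lambda$ from the $(k+1)$-dimensional space $\mathcal A_y$ to $\mathbb R^k$ has a one-dimensional kernel $\mathbb RL$, and is onto. By (4),
$$L\,c_\lambda\cdot\nabla\varphi=2La_\lambda-2\lambda a_L\qquad(\lambda\in\mathcal A_y).$$
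Hence our parameter lies in $Z$. Also, $\varphi$ is not a polynomial of degree at most $2$, since otherwise every $\lambda r=r_\lambda$ would be affine. Equation (5) now reads
$$\psi=(r-2M)\varphi+b\cdot\nabla\varphi.\tag{6}$$
By (1), two cases remain.

*Case $\Omega\subset Z_3$.* Then $\psi$ is a polynomial of degree at most $3$. But $\deg\varphi=3$ and $r=2a_1-c_1\cdot\nabla\varphi$ is a nonconstant polynomial. So the right side of (6) has degree at least $4$, a contradiction.

*Case $\Omega\subset Z\setminus Z_3$.* Every $\varphi_{\varepsilon x_1}$ has the form (2), and its parameters $(q,\kappa,L)$ are continuous at $\varepsilon=0$. Indeed, $L$ is determined up to scale by the closed condition defining $Z$. Then $q$ and $\kappa$ converge by linear independence.

The derivatives of $q+\kappa\log L$ with respect to the parameters are the monomials of degree at most $2$, the function $\log L$, and the functions $\kappa y_i/L$. These are linearly independent analytic functions. So evaluation at finitely many suitable points, chosen where $\psi$ exists, gives local coordinates on the parameter space. The parameters are therefore differentiable at $\varepsilon=0$, and
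$$\psi=\dot\kappa\log L+(\text{a rational function}).$$
The functions $r$ and $\nabla\varphi$ are rational, while $\log L$ is not. Comparing with (6) gives $\kappa(r-2M)=\dot\kappa$. So $r$ is constant, a contradiction.

**Step 4. Integration.** Let $\lambda\in\mathcal A_y$. By Step 3, the field $B_\lambda^--(\lambda r/2,\,0)$ is affine. By (3) and (4) it is tangent to $\partial S$ almost everywhere, so it lies in the Lie algebra of $\operatorname{Aut}S$. It is odd under $x\mapsto-x$, so it vanishes by Lemma 4. Thus $c_\lambda=0$, and the linear part of $B_\lambda$ preserves $\mathbb R^j\times0$.

Return to the original coordinates. Let $\mathcal A_\ell$ be the space of affine functions constant in the directions of $E_\ell$. We have shown that, for almost every $\ell$, the derivative of $\ell\mapsto E_\ell$ vanishes on $\mathcal A_\ell$.

Fix $\ell_0\in\Omega$ and $\lambda\in\mathcal A_{\ell_0}$. Let $V(\ell)$ be the orthogonal projection of $\lambda$ onto $\mathcal A_\ell$. This is a Lipschitz vector field, so its local flow is bi-Lipschitz and preserves null sets. By Fubini's theorem, $E_\ell$ is constant along almost every trajectory. By continuity it is constant along all of them.

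Hence $V$ is also constant along trajectories, and the trajectory from $\ell_0$ is $\ell_0+t\lambda$. Since $\Omega$ is convex, $E_{\ell_0+\lambda}=E_{\ell_0}$ whenever $\ell_0+\lambda\in\Omega$. This is the assertion. ∎

## 6. Extending the symmetries

In this section we assume (R) and the conclusion of Proposition 7. For $H\in\Omega$, let $W_H$ be the union of the members of $\Omega$ parallel to $H$. It is an open slab.

**Lemma 8.** The chosen $O(j)$-symmetry of $K\cap H$ extends to an affine $O(j)$ of $\mathbb R^n$, denoted $G_H$, that moves points parallel to $E(H)$ and preserves $K\cap W_H$.

*Proof.* Write $\mathbb R^n=E(H)\times\mathbb R^{k+1}$. Let $\pi$ be the second projection, and put $\Delta=\pi(\operatorname{int}K)$ and $\Pi_0=\pi H$.

Let $\Pi$ be any hyperplane of $\mathbb R^{k+1}$ near $\Pi_0$. By Proposition 7, the fibres of $K$ over $\Pi\cap\Delta$ are mutually homothetic ellipsoids (segments if $j=1$). Their centre $\mu\in E(H)$ is an affine function on $\Pi\cap\Delta$.

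Choose such a $\Pi_1\ne\Pi_0$ that meets $\Pi_0$ inside $\Delta$. The affine functions on $\Pi_0$ and $\Pi_1$ agree on the intersection, so they have a common affine extension. After a shear, $\mu=0$ on both.

There is a nonempty open set of nearby $\Pi$ for which $\Pi\cap\Pi_0$ and $\Pi\cap\Pi_1$ are distinct hyperplanes of $\Pi$, both meeting $\Delta$. On each such $\Pi$ we have $\mu=0$, and the fibres are homothetic to those over $\Pi_0$. These $\Pi$ cover a neighbourhood of a point of $\Pi_0\cap\Delta$. Every sufficiently close parallel of $\Pi_0$ meets that neighbourhood in a relatively open set. So the same two properties hold on its whole intersection with $\Delta$.

Thus, over a slab around $\Pi_0$, the fibres are homothetic ellipsoids whose centre is an affine function. The same argument applies to each member of $\Omega$ parallel to $H$. The shapes and affine functions agree on overlaps, so they are the same throughout $W_H$. They define $G_H$. ∎

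**Proposition 9.** If also $\Omega\subset\mathcal M$, then for each $H\in\Omega$ the group $G_H$ lies in an affine $O(j+1)$ that preserves $K$.

*Proof.* Choose coordinates $(x,y,z)$ in which $H=\{z=0\}$ and $G_H$ acts in the standard way on $x\in\mathbb R^j$. Put $H^\varepsilon=\{z=\varepsilon x_1\}$. For small $\varepsilon$, the subspace $E(H^\varepsilon)$ contains a unique vector $e_1+c_\varepsilon$ with $c_\varepsilon\in\{x=0\}$. We have $c_\varepsilon\to0$. For $\varepsilon\neq0$ we have $c_\varepsilon\ne0$, since its $z$-component is $\varepsilon$.

Let $\sigma_\varepsilon\in G_{H^\varepsilon}$ be the reflection with this direction. Its mirror bisects the chords of $K$ in that direction near $H$, so $\sigma_\varepsilon\to\sigma_0$. Write
$$\sigma_\varepsilon(p)=p-2\big(x_1-a_\varepsilon(p)\big)(e_1+c_\varepsilon),$$
where $a_\varepsilon$ is affine, $a_\varepsilon\to0$ and $da_\varepsilon(e_1+c_\varepsilon)=0$.

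Put $\tau=|a_\varepsilon|+|c_\varepsilon|$. Along a sequence $\varepsilon\to0$, the pair $(a_\varepsilon,c_\varepsilon)/\tau$ tends to some $(a,c)\neq0$ with $da(e_1)=0$. Then
$$\frac{\sigma_\varepsilon\sigma_0-\mathrm{id}}{2\tau}\longrightarrow X=x_1c+a\,e_1 .$$
For small $\varepsilon$, the maps $\sigma_\varepsilon\sigma_0$ send a fixed neighbourhood of $H\cap\partial K$ in $\partial K$ into $\partial K$. So $X$ is tangent there. By Theorem 3, its flow preserves $K$, and so has bounded trajectories. In particular $c\ne0$, since otherwise the flow would consist of shears or translations.

Average $X$ with its conjugate under the element of $G_H$ that negates $x_2,\dots,x_j$. The result is still tangent near $H\cap\partial K$. So we may assume that $a$ does not depend on $x$.

Along the flow, $\dot x_1=a$, $\dot a=da(c)\,x_1$, and $(y,z)$ has velocity $x_1c$. Boundedness forces $da(c)=-\kappa^2<0$. Take as coordinates $x$, $u=a/\kappa$, and $k$ independent linear functions of $(y,z)$ vanishing on $c$. Then
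$$X=\kappa\,(u\,\partial_{x_1}-x_1\partial_u).$$

The infinitesimal rotations in $G_H$ are also tangent near $H\cap\partial K$, so their flows preserve $K$. Together with the flow of $X$, they generate $SO(j+1)$ acting on $(x,u)$. Since $j+1\ge2$, this group has the same orbits as $O(j+1)$. Hence $K$ is invariant under $O(j+1)$, which contains $G_H$. ∎

## 7. Proof of Theorem 1

We first treat ellipsoidal sections, using a classical interpolation argument.

**Lemma 10.** If the sections by all hyperplanes in a nonempty open set $\Omega\subset\mathcal M$ are ellipsoids, then $K$ is an ellipsoid.

*Proof.* Fix $H_*\in\Omega$ and $o\in H_*\cap\operatorname{int}K$. For $H\in\Omega$ through $o$, let $q_H$ be the quadratic polynomial on $H$ that vanishes on $H\cap\partial K$ and equals $-1$ at $o$. These polynomials agree on pairwise intersections, as one sees on lines through $o$.

Take three such hyperplanes with independent normals. Viewing them as coordinate hyperplanes, we find a quadratic polynomial $Q$ on $\mathbb R^n$ that extends all three polynomials. For generic $H\in\Omega$ through $o$, the difference $Q|_H-q_H$ vanishes on three distinct hyperplanes of $H$, so it is zero. By continuity, $Q$ vanishes on a neighbourhood of $H_*\cap\partial K$ in $\partial K$.

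The affine fields $(\partial_aQ)\partial_b-(\partial_bQ)\partial_a$ are tangent on that neighbourhood. By Theorem 3 they are tangent everywhere. So $\nabla Q$ is normal to $\partial K$ at every regular point. Hence $Q$ is constant, and therefore zero, on the connected Lipschitz hypersurface $\partial K$.

On each line through $o$, the polynomial $Q$ has a zero on either side of $o$, and $Q(o)=-1$. So its quadratic part is positive definite, and $K=\{Q\le0\}$. ∎

**Proposition 11.** Let $\Omega\subset\mathcal M$ be nonempty and open, and let $1\le i\le n-1$.

(a) If each $K\cap H$, $H\in\Omega$, is invariant under an affine $O(i)$, then $K$ is invariant under an affine $O(i+1)$.

(b) If each is an ellipsoid or is invariant under a Euclidean $O(i)$, then $K$ is an ellipsoid or is invariant under a Euclidean $O(i+1)$.

*Proof.* We may assume that $K$ is not an ellipsoid. Having an ellipsoidal section is a closed condition on $H$. By Lemma 10, we may shrink $\Omega$ so that it lies in a chart and no section in it is an ellipsoid.

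(a) Apply Lemma 5 to the set of all round pairs of dimension $i$. We obtain (R) with $j\ge i$. Propositions 7 and 9 give the conclusion.

(b) Apply Lemma 5 to the closed set of round pairs $(\ell,E)$ of dimension $i$ for which $O(E)$ corresponds to a group of isometries of $H_\ell$. Then apply Propositions 7 and 9. For each $H$ in a smaller open set, we obtain an $i$-dimensional subspace $E'_H$ parallel to $H$ with this property: each nonzero $e\in E'_H$ is the direction of an affine reflection of $K$ that is isometric on $H$. (For $i=1$, the remaining step is the main theorem of [3].)

Put the origin at the centroid of $K$, and let $A$ be the inverse of its covariance matrix. The group $\operatorname{Aut}K$ preserves the inner product $\langle A\cdot,\cdot\rangle$. So a reflection of $K$ with direction $e$ has mirror $(Ae)^\perp$.

Let $\mathcal D\subset\mathbb R^n\setminus0$ be the set of directions of reflections of $K$. Each lies in a maximal round subspace for $\operatorname{Aut}K$, which is proper because $K$ is not an ellipsoid. By Lemma 4, $\mathcal D$ is a null set. So is its image under the smooth map
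$$\Phi(e)=Ae-\frac{\langle Ae,e\rangle}{|e|^2}\,e .$$
Note that $\Phi(te)=t\Phi(e)$ for $t\neq0$.

Let $\xi$ be a normal vector of $H$, and let $0\ne e\in E'_H$. The reflection with direction $e$ is isometric on $H$, so $\Phi(e)\in\mathbb R\xi$. If $\xi\notin\Phi(\mathcal D)$, this forces $\Phi(e)=0$, and the reflection is an isometry of $\mathbb R^n$.

Therefore, for almost every $\xi$ in an open cone, $\xi^\perp$ contains an $i$-dimensional subspace that is round for the isometry group of $K$. If all these subspaces were maximal, there would be only countably many by Lemma 4. The vectors $\xi$ would then form a null set. So one of them lies in a round subspace of dimension $i+1$. ∎

**Proof of Theorem 1.** For $d=n-1$, the "only if" statements follow from Theorem 3 and Proposition 11. For general $d$, apply this case to each $(d+1)$-dimensional section, and repeat.

Conversely, suppose $K$ is invariant under an $O(j+n-d)$ that moves points parallel to a $(j+n-d)$-dimensional subspace $E$. The direction space of any $d$-flat meets $E$ in dimension at least $j$. The reflections whose directions lie in a $j$-dimensional subspace of this intersection preserve the flat, and generate the required $O(j)$. Finally, sections of ellipsoids are ellipsoids. ∎

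## 8. Proof of Theorem 2

It suffices to treat $n=3$. Applied to the three-dimensional sections of a body in $\mathbb R^n$, that case gives every plane section a mirror symmetry. Theorem 1 with $d=2$, $j=1$ then finishes the proof.

So let $n=3$, and let $\Omega\subset\mathcal M$ be a small ball in a chart. In the affine case put $T_\ell=P_\ell$. In the Euclidean case, choose a Lipschitz family $T_\ell$ such that $w\mapsto(T_\ell w,\ell(T_\ell w))$ is an isometry onto $H_\ell$ taking $0$ to the centroid of the section. In both cases, the relevant symmetries of the section are the elements of $O(2)$ that preserve $S_\ell=T_\ell^{-1}C_\ell$.

If every $S_\ell$ is preserved by a reflection in $O(2)$, then Proposition 11 applies. Suppose not. Having such a reflection is a closed condition, so we may shrink $\Omega$ until no $S_\ell$ has one. Each $S_\ell$ is then invariant under a rotation of prime order. By Baire's theorem, we may assume that the order $p$ is the same throughout $\Omega$.

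Work at a good parameter. Identify $\mathbb R^2$ with $\mathbb C$, with coordinate $\zeta$, and regard $\nu$ as a unit complex number. Put $\omega=e^{2\pi i/p}$. Let $v_0$ be the average of $v$ over the rotations by powers of $\omega$.

Extend Lemma 6 complex-linearly to $\lambda=\zeta$. It says that $\zeta v$ is a rotation-invariant function plus a linear combination of
$$\nu,\quad\bar\nu,\quad\zeta\nu,\quad\bar\zeta\nu,\quad\zeta\bar\nu,\quad\bar\zeta\bar\nu .$$
Project onto the functions satisfying $f(\omega\zeta)=\omega f(\zeta)$. This gives
$$\zeta v_0=\alpha\nu+\beta\,\bar\zeta^{\,p-2}\bar\nu\tag{7}$$
with constants $\alpha,\beta$, where $\beta=0$ if $p>3$.

Parametrize $\partial S$ counterclockwise by arclength, so that $\nu=-i\zeta'$. Multiply (7) by $\bar\zeta$. The left side becomes real, so
$$\operatorname{Re}(\alpha\bar\zeta\zeta')=\operatorname{Re}(\beta\bar\zeta^{\,p-1}\bar\zeta').$$
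Integrating around the curve shows that $\alpha$ is real, because $\oint\bar\zeta\,d\zeta=2i\operatorname{area}S$. Hence $\alpha|\zeta|^2/2-\operatorname{Re}(\beta\bar\zeta^p)/p$ is constant on $\partial S$. After a rotation, the radial function $\rho$ of $S$ satisfies
$$a\rho^2+b\rho^p\cos p\theta=h,\qquad\text{where } a=\alpha/2,\quad b=|\beta|/p.\tag{8}$$

We claim that $a=b=0$. If $b=0\ne a$, then $S$ is a disc, which has reflections. Suppose $b\ne0$. Then $h\ne0$, since otherwise a zero of $\cos p\theta$ gives $a=0$, and then $b=0$.

If $p=2$, then (8) shows that $\rho$ is even in $\theta$.

If $p=3$, put $t(\theta)=1/\rho(\theta)$. The polynomial $hs^3-as-b\cos3\theta$ has the roots $t(\theta)$ and $-t(\theta+\pi)$. Its third root is therefore $t(\theta+\pi)-t(\theta)$. Since $-1=\omega+\omega^2$, subadditivity and invariance of the gauge of $S$ give $t(\theta+\pi)\le2t(\theta)$. So $t(\theta)$ is the largest root, and $\rho$ is again even.

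In both cases $S$ has a reflection, a contradiction. This proves the claim.

By (7), $v_0=0$, so $\int_{\partial S}v\,ds=0$. Apply Lemma 6 with $T$ constant, $G$ trivial and $\lambda=1$. By dominated convergence in polar coordinates, the derivative of $\operatorname{area}C_{\ell+t}$ at $t=0$ is a multiple of this integral. So it vanishes for almost every $\ell\in\Omega$. The area is Lipschitz in $\ell$, so parallel sections in $\Omega$ have equal areas.

By the equality case of the Brunn–Minkowski inequality, the part of $K$ between two such sections is a cylinder. So a nonzero constant vector field is tangent to $\partial K$ near $H\cap\partial K$, for some $H\in\mathcal M$. By Theorem 3, $K$ is invariant under a nonzero translation. This is impossible. ∎

## 9. The higher-dimensional conjectures

For $n\ge4$, the paper [1] proposes three versions of Bezdek's hypothesis. Every hyperplane section (i) has a line of symmetry, (ii) has a mirror symmetry, or (iii) is a body of revolution.

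Theorem 1(b) characterizes the bodies satisfying (ii). They are the ellipsoids and the bodies invariant under all rotations about an $(n-2)$-flat.

Under (iii), $K$ is a body of revolution, as conjectured in [1]. By Theorem 1(b), only an ellipsoid $\{\langle Ap,p\rangle\le1\}$ needs checking. Choose $\xi$ orthogonal to no eigenspace of $A$. By (iii), there are a number $\mu$ and a subspace $E\subset\xi^\perp$ of dimension $n-2\ge2$ with $(A-\mu)E\subset\mathbb R\xi$. So $\mu$ is an eigenvalue. By the choice of $\xi$, the image of $A-\mu$ does not contain $\xi$. Hence $E\subset\ker(A-\mu)\cap\xi^\perp$, and $\mu$ has multiplicity at least $n-1$.

Neither (i) nor (ii) forces $K$ to be an ellipsoid or a body of revolution about a line. Take the product of two discs in $\mathbb R^4$. Every hyperplane is preserved by a reflection in each factor, and their product acts on it as a half-turn about a line. But the extreme points form a torus, which cannot be a union of $O(3)$-orbits.
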